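\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Ma}{M}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}

\title{Squarefree discriminants of polynomials with a positive proportion of prescribed coefficients}
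\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix up to $cn$ coefficients, in arbitrary positions, of an integer polynomial of large degree $n$. We prove that, as the other coefficients vary, the discriminant is squarefree with the density predicted by local conditions, and that the same holds for the property of defining a maximal order. The main tool is a tail estimate for polynomials of height $H$ which saves a factor $H^{cn}$, where earlier estimates save less than $H$.
\end{abstract}
\tableofcontents

\section{Introduction}

Our goal is to find how often the discriminant of an integer polynomial is squarefree when many of its coefficients are fixed in advance. Let $V_n$ be the lattice of polynomials $f=a_nx^n+\dots+a_0$ with integer coefficients, and order them by the height $\|f\|=\max|a_i|$. We also view $f$ as a binary form of degree $n$, and write $\Delta(f)$ for the discriminant of this form.

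We treat a second property at the same time. Say that $f$ is \emph{singular} at a closed point of $\PP^1_\Z$ if it lies in the square of the maximal ideal there. It is \emph{regular at $p$} if this happens at no point above $p$, and \emph{regular} if it is regular at every $p$. A monic irreducible $f$ is regular exactly when $\Z[x]/(f)$ is the ring of integers of its fraction field.

Bhargava, Shankar and Wang found the densities of both properties for monic polynomials ordered by a weighted height \cite{BSW1}, and for all of $V_n$ \cite{BSW2}. These results answer a conjecture of Lenstra (see \cite{ABZ}) in the weighted ordering, and the case $\PP^1_\Z$ of Poonen's arithmetic Bertini conjecture \cite[\S 5]{PoonenBertini}. Their method also handles monic polynomials with $a_{n-1}=0$ in the weighted ordering \cite{BSW1,BSW3}, and it has been extended to the quartics $x^4+ax+b$ \cite{SW} and to prime coefficients \cite{ISW}. Sanjaya \cite{Sanjaya} computed the local densities for monic polynomials with one or two further coefficients fixed, but the tail estimates needed to make these results global were missing. For general families, the available approach assumes the $abc$ conjecture \cite{PoonenSqf}.

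Over finite fields, one can prescribe a positive proportion of the coefficients of an irreducible or squarefree polynomial \cite{Ha,OS}. We prove a result of this strength for discriminants over $\Z$. Throughout the paper,
\[
c=10^{-6},\qquad n\ge 10^7 \text{ is fixed},\qquad H\to\infty .
\]
These constants have not been optimised, but the method does require $n$ to be large. For a coset $\cF$ of a sublattice of $V_n$, put $\cF(H)=\{f\in\cF:\|f\|\le H\}$. Let $\alpha_p$ be the $p$-adic density in $\cF$ of the condition $p^2\nmid\Delta(f)$, and let $\beta_p$ be the $p$-adic density of regularity at $p$.

\begin{theorem}\label{theo:main}
Let $J\subset\{0,\dots,n\}$ have at most $cn$ elements, and let $\cF$ be the set of $f\in V_n$ whose coefficients $a_j$, $j\in J$, take given integer values. Assume that neither $a_0$ nor $a_n$ is prescribed to be zero, and put $d=n+1-\#J$. Then
\begin{align*}
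\#\{f\in\cF(H):\Delta(f)\text{ is squarefree}\}&=\#\cF(H)\prod_p\alpha_p+O(H^{d-1/50}),\\
\#\{f\in\cF(H):f\text{ is regular}\}&=\#\cF(H)\prod_p\beta_p+O(H^{d-1/50}),
\end{align*}
where $\#\cF(H)\sim(2H)^d$. Both products are positive provided that
\begin{enumerate}
\item $a_0$ is prescribed to be $\pm1$, or neither $a_0$ nor $a_1$ is prescribed; and
\item $a_n$ is prescribed to be $\pm1$, or neither $a_n$ nor $a_{n-1}$ is prescribed.
\end{enumerate}
\end{theorem}

For instance, give arbitrary values to any $cn-1$ or fewer of the coefficients $a_2,\dots,a_{n-1}$ of a monic polynomial. Then $\Z[x]/(f)$ is still the ring of integers of a number field for a positive proportion of the remaining choices.

The proof applies to more general linear conditions. We call a coset $\cF=f_0+\Lambda$ of a sublattice $\Lambda\subset V_n$ of rank $d$ \emph{admissible} if
\begin{enumerate}
\item[(A0)] its codimension $k=n+1-d$ is at most $cn$;
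\item[(A1)] the members of $\cF$ have no common zero in $\PP^1(\C)$;
\item[(A2)] for each $\xi\in\C\setminus\Q$ there are $u,v\in\Lambda$ with $(uv'-u'v)(\xi)\ne0$.
\end{enumerate}

\begin{theorem}\label{theo:linear}
The two asymptotic formulas of Theorem \ref{theo:main} hold for every admissible family $\cF$.
\end{theorem}

One may take for $\cF=\Lambda$ the hyperplane sections of a smooth rational curve of degree $n$, parametrised over $\Q$, which spans a projective space of dimension at least $(1-c)n$. Theorem \ref{theo:linear} is then an unconditional arithmetic Bertini theorem for an incomplete linear system.

The difficulty lies in the large primes. Following \cite{BhaSieve,BSW1}, a square factor $p^2$ of $\Delta(f)$ is called \emph{strong} if $p^2\mid\Delta(f+pu)$ for all $u\in V_n$, and \emph{weak} otherwise. Strong factors are controlled by the Ekedahl sieve. A weak factor forces $f$ to be singular at a point of $\PP^1(\F_p)$, and for such $f$ we prove the following tail estimate.

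\begin{theorem}\label{theo:tail}
For $H,Y\ge1$, the number of irreducible $f\in\Z[x]$ of degree $n$ with $\|f\|\le H$, such that $p^2\mid f(r)$ and $p\mid f'(r)$ for some integer $r$ and some prime $p>Y$, is
\[
O\left(\frac{H^{n+4}}{Y}+H^{(1-c)n}\right).
\]
The implied constant depends only on $n$.
\end{theorem}

However large $Y$ is, the estimate for weak factors in \cite[Theorem 5]{BSW2} saves less than $H^{1/n}$ on the trivial bound $H^{n+1}$. The estimates for monic polynomials in \cite{AGH,BSW3} save less than one power of the weighted height. A family of codimension $k$ has relative size $H^{-k}$, so it could lie entirely inside the exceptional set of such an estimate. Theorem \ref{theo:tail} rules this out for all $k\le cn$.

The idea of the proof is as follows. Suppose that $f$ is singular at $\fm=(p,x-r)$, with $p=H^{\delta n}$. Let $g$ be the smallest polynomial in $\fm$, and let $\xi$ be a root of $g$. Then $f(\xi)$ generates an ideal of the form $\fp^2\fb$, where $\fp$ has norm $p$. We enumerate $g$ and the cofactor $\fb$. These determine the class of $\fp$ up to $2$-torsion, which is small on average over $g$. For $\delta\ge1/4$ this gives a bound of about $H^{(2\sqrt\delta-\delta)n}$, which is enough unless $\delta$ is close to $1$. In that last range $f$ defines a field of small discriminant, and a root of $f$ can be recovered from two short equations.

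Several ingredients come from earlier work. Factorisations $\fp^2\fb$ in a fixed number field are standard in the study of power-free values \cite{Nair}. The description of $2$-torsion classes by pairs of symmetric matrices is taken from Wood \cite{Wood2}, and our bound for the number of such pairs is a crude version of the counts in \cite{BGW,HSV}. Describing a field by short equations is an idea of Couveignes \cite{Couveignes}; see also \cite{EV,LOT}.

Section \ref{sec:prelim} collects facts about rings attached to polynomials and about admissible families. Section \ref{sec:torsion} bounds the average $2$-torsion. The core of the paper is Section \ref{sec:count}, which contains the two counts just described. Theorem \ref{theo:tail} only helps for a family once $p$ exceeds about $H^k$, so Section \ref{sec:medium} deals with smaller primes by moving $f$ inside the family. We assemble the proofs in Section \ref{sec:final}, and check the positivity of the local densities in Appendix \ref{app:local}.

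\subsection{Notation}

For $j\ge0$, $V_j$ is the lattice of integer polynomials of degree at most $j$. We write $\Ma(u)$ for the Mahler measure. It is multiplicative, it is at least $1$ on non-zero integer polynomials, and $\Ma(u)\asymp\|u\|$ in bounded degree. An element of $V_n$ is called \emph{irreducible} if it has degree $n$ and is irreducible over $\Q$.

Implied constants may depend on the degrees involved, on $\cF$ and on $\eps$. The number $\eps>0$ is arbitrarily small and may change from line to line. We always take $H$ sufficiently large.

We use two facts about lattices $\Gamma$ of bounded rank \cite{Cassels}. First, $\Gamma$ has a \emph{reduced basis}, whose lengths are comparable to the successive minima and have product comparable to the covolume. Second, the last minimum of $\Gamma$ times the first minimum of its dual is $O(1)$.

\section{Preliminaries}\label{sec:prelim}

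\subsection{Rings attached to polynomials}\label{subs:rings}

Let $F\in\Z[x]$ be primitive of degree $N\ge1$, with leading coefficient $a_N$ and $\Delta(F)\neq0$. Let $\xi$ be the image of $x$ in $K=\Q[x]/(F)$, and write $F(x)/(x-\xi)=\sum_j b_jx^{N-1-j}$. We recall the following from \cite{BM} and \cite[\S 2]{Wood1}.

The subscheme of $\PP^1_\Z$ defined by $F$ is $\Spec R_F$, where $R_F\subset K$ is the order with basis $1,b_1,\dots,b_{N-1}$. Its discriminant is $\Delta(F)$. The fractional ideal $I=R_F+R_F\xi$ is invertible, of norm $1/|a_N|$. If $p\nmid a_N$, then $R_F\otimes\Z_p=\Z_p[x]/(F)$. The polynomial $F$ is regular at $p$ if and only if $R_F$ is maximal at $p$.

Lagrange interpolation gives $\Tr(b_j\xi^i/F'(\xi))=1$ if $i+j=N-1$, and $0$ for all other $0\le i,j<N$. Since $b_0=a_N$, we have in particular
\begin{equation}\label{eq:euler}
\Tr\frac{\xi^i}{F'(\xi)}=0\quad(0\le i\le N-2),\qquad \Tr\frac{\xi^{N-1}}{F'(\xi)}=\frac1{a_N}.
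\end{equation}
For $N\ge2$ it follows that the trace dual $R_F^\vee$ contains $F'(\xi)^{-1}I^{N-2}$. Both lattices have norm $1/|\Delta(F)|$, so
\begin{equation}\label{eq:dual}
R_F^\vee=F'(\xi)^{-1}I^{N-2}.
\end{equation}

\begin{lemma}\label{lem:ideals}
An order $R$ of rank $N$ and discriminant $D$ has $O(B^{1+\eps}|D|^\eps)$ invertible ideals of index at most $B$.
\end{lemma}
\begin{proof}
Invertible ideals are locally principal, so the sum of $(\Nm\fb)^{-1-\eps}$ over them is an Euler product. For $p\nmid D$ the local factor is at most $(1-p^{-1-\eps})^{-N}$.

For $p\mid D$, give $R_p=R\otimes\Z_p$ volume $1$. The generators of a principal ideal $\fb\subset R_p$ form a set of volume $\vol(R_p^\times)/\Nm\fb$, and these sets are disjoint. So the local factor is at most $\vol(R_p^\times)^{-1}\le2^N$. The whole sum is therefore $O(|D|^\eps)$, which gives the lemma.
\end{proof}

\subsection{Singular points}

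From now on, a \emph{point above $p$} means an ideal $\fm=(p,x-r)$ of $\Z[x]$. We have $f\in\fm^2$ if and only if $p^2\mid f(r)$ and $p\mid f'(r)$. Thus $f$ is singular at an element of $\PP^1(\F_p)$ if and only if $f\in\fm^2$ for such an $\fm$, or else $p^2\mid a_n$ and $p\mid a_{n-1}$. Elements outside $\fm$ are units modulo $\fm^2$, so
\begin{equation}\label{eq:primary}
au\in\fm^2\ \text{ and }\ u\notin\fm^2\quad\Longrightarrow\quad a\in\fm.
\end{equation}

The next lemma is well known; compare \cite{ABZ,BSW2}.

\begin{lemma}\label{lem:weak}
Let $f\in V_n$.
\begin{enumerate}
\item If $f$ is not regular at $p$, then $p^2\mid\Delta(f)$.
\item Let $p>n$ and $p^2\mid\Delta(f)$. Suppose that $f\bmod p$ has exactly one multiple root in $\PP^1(\overline{\F}_p)$, and that this root is double. Then $f$ is singular at an element of $\PP^1(\F_p)$. The supposition holds whenever $p^2$ is a weak factor of $\Delta(f)$.
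\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is clear if $p\mid f$ or $\Delta(f)=0$. Otherwise, after a change of variables and removal of the content, it follows because $R_f$ is not maximal at $p$.

In part 2 the double root is rational, and we move it to $0$. By Hensel's lemma, $f$ has a factor $x^2+e_1x+e_0\equiv x^2$ over $\Z_p$, and $\Delta(f)$ is a unit times $e_1^2-4e_0$. Hence $p^2\mid e_0$, and $f\in(p,x)^2$.

Finally, $\Delta(f)$ is a $p$-adic unit times the Sylvester determinant of the two partial derivatives of the form $f$. If the supposition fails, these derivatives have a common factor of degree at least $2$ modulo $p$. The Sylvester matrix then has corank at least $2$ modulo $p$, so $p^2$ is a strong factor.
\end{proof}

\subsection{Admissible families}\label{subs:families}

Let $\cF=f_0+\Lambda$ be admissible. Choose a basis $u_1,\dots,u_d$ of $\Lambda$, and identify $\cF$ with $\Z^d$ through $t\mapsto f_t=f_0+\sum t_iu_i$. Put
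\[
W_{ij}=u_iu_j'-u_i'u_j,
\]
and let $\Sigma\subset\C$ be the set of common zeros of the $W_{ij}$. By (A2), $\Sigma$ is a finite subset of $\Q$. We shall use three basic facts.
\begin{enumerate}
\item[(F1)] We have $\#\cF(H)\asymp H^d$, and $t=O(H)$ on $\cF(H)$. For $q\le H$, each class of $t$ modulo $q$ contains $q^{-d}\#\cF(H)+O((H/q)^{d-1})$ members of $\cF(H)$.
\item[(F2)] For $B\geq1$, the elements of $V_n$ of height at most $B$ lie in $O(B^k)$ classes modulo $\Lambda$.
\item[(F3)] All but $O(H^{d-1/2}\log H)$ members of $\cF(H)$ are irreducible. In particular, $\Delta(f_t)$ is not the zero polynomial.
\end{enumerate}
The first two are elementary. For the third, $f_t$ has degree $1$ in $t$, so by (A1) it is irreducible in $\Q[t,x]$ and has degree $n$ in $x$. The stated bound is then Cohen's quantitative form of Hilbert's irreducibility theorem \cite{Cohen}.

\begin{lemma}\label{lem:small}
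For all sufficiently large $p$ and all $H\ge p$, the number of $f\in\cF(H)$ that are singular at an element of $\PP^1(\F_p)$ is $O(H^d/p^2+H^{d-1})$.
\end{lemma}
\begin{proof}
Fix $i,j$ with $W_{ij}\neq0$, and suppose first that $p\nmid W_{ij}(r)$. Fix the coordinates other than $t_i,t_j$. The congruences $f(r)\equiv f'(r)\equiv0\pmod p$ then determine $t_i$ and $t_j$ modulo $p$. One of $u_i(r),u_j(r)$ is prime to $p$, say $u_i(r)$, and then $t_j$ determines $t_i$ modulo $p^2$. So each such $r$ contributes $O(H^{d-2}(H/p)(1+H/p^2))$.

There remain $O(1)$ elements of $\PP^1(\F_p)$. If some $u_h$ is non-zero at such an element, then $t_h$ is determined modulo $p^2$ by the other coordinates, and the contribution is $O(H^{d-1}(1+H/p^2))$. Otherwise, as $p$ is large, $f_0$ is non-zero there by (A1), and the contribution is zero.
\end{proof}

\begin{lemma}\label{lem:codim}
There is a closed subscheme $Z\subset\A^d_\Z$, with $Z_\C$ of codimension at least $2$, which has the following property. If $f_t$ is not regular at $p$, then $f_t$ is singular at an element of $\PP^1(\F_p)$, or $t\bmod p\in Z(\F_p)$.

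If $\Delta(f_t)$ is squarefree in $\Q[t]$, the same statement holds for $p>n$ with the hypothesis $p^2\mid\Delta(f_t)$.
\end{lemma}
\begin{proof}
For the second statement, let $Z$ be defined by $\Delta(f_t)$ and its partial derivatives. Outside $Z$ the factor $p^2$ is weak, and Lemma \ref{lem:weak} applies.

For the first, let $s$ be the product of the primitive linear polynomials with a root in $\Sigma$. Let $X\subset\A^{d+2}_\Z$ be the scheme of triples $(t,\xi_1,\xi_2)$ with
\[
f_t(\xi_i)=f_t'(\xi_i)=0\quad(i=1,2),\qquad s(\xi_1)s(\xi_2)(\xi_1-\xi_2)\ne0,
\]
and let $Z$ be the closure of its image in $\A^d_\Z$. If $f_t$ is singular at a closed point of degree at least $2$ over $\F_p$, then $f_t\bmod p$ has two conjugate multiple roots outside $\F_p$. Hence $t\bmod p\in Z(\F_p)$.

Suppose that a component $X_0$ of $X_\C$ has image of dimension at least $d-1$. The tangent space at a general point of $X_0$ then maps onto a subspace $T\subset\Lambda\otimes\C$ of dimension at least $d-1$. Differentiating $f_t(\xi_i)=0$ shows that all $u\in T$ vanish at $\xi_1$ and $\xi_2$. Evaluation at $\xi_i\notin\Sigma$ is non-zero on $\Lambda$, so the map $\varphi=(u_1:\dots:u_d)$ takes the same value at $\xi_1$ and $\xi_2$.

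Moreover $\xi_1$ is not constant on $X_0$, because a double root at a fixed $\xi\notin\Sigma$ imposes two independent conditions on $t$. So $\varphi$ has degree at least $2$ onto its image. This image spans $\PP^{d-1}$, and therefore has degree at least $d-1$. We obtain $n\ge2(d-1)$, contradicting (A0).
\end{proof}

\section{Two-torsion on average}\label{sec:torsion}

For $F$ as in Section \ref{subs:rings}, put $T(F)=\#\Pic(R_F)[2]$.

\begin{prop}\label{prop:torsion}
Let $m\ge1$ and $G\ge1$. The sum of $T(g)$ over the primitive irreducible polynomials $g$ of degree $m$ with $\|g\|\le G$ is $O(G^{m+2+\eps})$.
\end{prop}

Much finer results are known for odd $m$ \cite{HSV}. We need all degrees and all orders, so we give a direct proof.

\subsection{Constructing pairs of matrices}

The group $\GL_N(\Z)$ acts by change of basis on pairs $(A,B)$ of integral symmetric $N\times N$ matrices. The following is a special case of the construction in \cite{Wood2}.

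\begin{lemma}\label{lem:pairs}
If $F$ has odd degree $N\ge3$, then $\Pic(R_F)[2]$ injects into the set of orbits of pairs with $\det(xA-B)=\pm F$.
\end{lemma}
\begin{proof}
For each class choose a representative $\fa$ and an element $\alpha$ with $\fa^2=\alpha R_F$. On the lattice $L=\fa I^{(N-3)/2}$ define
\[
A(v,w)=\Tr\frac{vw}{\alpha F'(\xi)},\qquad B(v,w)=A(\xi v,w).
\]
By \eqref{eq:dual}, the dual of $L$ with respect to $A$ is $\alpha I^{N-2}L^{-1}=LI$. It contains $L$ and $\xi L$, so $A$ and $B$ are integral. Also $|\det A|=[LI:L]=|a_N|$, whence $\det(xA-B)=\pm F$.

The orbit determines $L$ together with the operator $\xi=A^{-1}B$ on $L\otimes\Q$. It therefore determines the $R_F$-module $L$, and so the class of $\fa$.
\end{proof}

\subsection{Reduction theory}

\begin{lemma}\label{lem:orbits}
Let $N\ge2$. There are $O(G^{N+1+\eps})$ orbits of pairs $(A,B)$ such that $F=\det(xA-B)$ has degree $N$, $\Delta(F)\ne0$ and $\|F\|\le G$.
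\end{lemma}
\begin{proof}
Put $X=G^{1/N}$. We first find a Euclidean norm on $\R^N$, giving $\Z^N$ covolume $1$, for which
\begin{equation}\label{eq:majorant}
|A(v,w)|,\ |B(v,w)|\ll X|v||w|.
\end{equation}
After a real rotation of the pencil spanned by $A$ and $B$, we may assume for this purpose that $|\det A|\asymp\|F\|$. The eigenvalues $\lambda$ of $A^{-1}B$ are then distinct and bounded. So $\R^N$ is an orthogonal sum of copies of $\R$ and $\C$, on which $(A,B)$ equals $\pm(vw,\lambda vw)$ and $(\operatorname{Re}vw,\operatorname{Re}\lambda vw)$ respectively. In these coordinates $\Z^N$ has covolume $|\det A|^{1/2}$, and rescaling gives \eqref{eq:majorant}.

Take a reduced basis $e_1,\dots,e_N$ of $\Z^N$, with $|e_i|\asymp t_i$. Here $t_1\le\dots\le t_N$ are powers of $2$ with $\prod t_i\asymp1$. In this basis the $(i,j)$ entries of $A$ and $B$ are $O(Xt_it_j)$. The same is true in each of the bases $e_j'=e_j+\sum_{i<j}c_{ij}e_i$ with $0\le c_{ij}<t_j/t_i$, of which there are
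\[
D(t)=\prod_{i<j}t_j/t_i.
\]
The stabiliser of $(A,B)$ acts by signs on the eigenlines of $A^{-1}B$, so has order at most $2^N$. Hence the orbit has $\gg D(t)$ representatives in the box defined by these bounds.

Suppose that $A$ and $B$ both vanish on $\langle e_1,\dots,e_i\rangle\times\langle e_1,\dots,e_{N-i}\rangle$ for some $1\le i\le N/2$. Then $\det(xA-yB)$ is divisible by the square of an $i\times i$ minor, contrary to $\Delta(F)\ne0$. Therefore
\begin{equation}\label{eq:cusp}
Xt_it_{N-i}\gg1\qquad(1\le i\le N-1).
\end{equation}
Multiplying these inequalities gives $t_N\ll X^{(N-1)/2}$, so only $O(G^\eps)$ tuples $t$ occur.

Put $\rho_{ij}=\max(1,(Xt_it_j)^{-1})$. The number of integral pairs in the box is
\[
\ll\prod_{i\le j}(Xt_it_j\rho_{ij})^2\asymp G^{N+1}\prod_{i,j}\rho_{ij}\prod_i\rho_{ii}.
\]
By \eqref{eq:cusp}, we have $\rho_{ij}\ll1$ if $i+j\ge N$, and $\rho_{ij}\ll t_{N-i}/t_j$ if $i+j<N$. Thus
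\[
\prod_{i,j}\rho_{ij}\ll\prod_{j<h<N}t_h/t_j,\qquad\prod_i\rho_{ii}\ll\prod_{i<N}t_N/t_i .
\]
So the box contains $O(G^{N+1}D(t))$ pairs, and each $t$ accounts for $O(G^{N+1})$ orbits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsion}]
For $m=1$ we have $T(g)=1$. For odd $m\ge3$, combine Lemmas \ref{lem:pairs} and \ref{lem:orbits}.

For even $m$, put $F=xg$. Away from the primes dividing $g(0)$, the scheme $\Spec R_F$ is the disjoint union of $\Spec R_g$ and $\Spec\Z$. Every class in $\Pic(R_g)$ contains an ideal prime to $g(0)$, so the restriction map $\Pic(R_F)\to\Pic(R_g)$ is surjective. Both groups are finite, and hence $T(g)\le T(F)$. Now apply the two lemmas with $N=m+1$.
\end{proof}

\section{Counting singular polynomials}\label{sec:count}

Theorem \ref{theo:tail} rests on the following two estimates.

\begin{prop}\label{prop:large}
Let $Y=H^{\delta n}$ satisfy $H^3\le Y\le H^n$. The number of pairs $(f,\fm)$, where $f\in V_n$ is irreducible, $\|f\|\le H$, $\fm$ is a point above a prime $p\in(Y,2Y]$ and $f\in\fm^2$, is
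\[
O\left(\frac{H^{n+4}+H^{2\sqrt\delta\,n+7}}{Y}\right).
\]
\end{prop}

\begin{prop}\label{prop:smalldisc}
The number of irreducible $f\in V_n$ with $\|f\|\le H$, such that the field $K=\Q[x]/(f)$ has discriminant $|D_K|\le H^{n/150}$, is $O(H^{0.99n+1})$.
\end{prop}

\subsection{The auxiliary polynomial}

We begin the proof of Proposition \ref{prop:large}. Define the \emph{size} of a non-zero $u\in\Z[x]$ to be $H^{\deg u}\Ma(u)^n$. For each point $\fm$ above a prime $p\in(Y,2Y]$, choose a non-zero $g=g_\fm\in\fm$ of least size, and write
\[
m=\deg g,\qquad G=\Ma(g),\qquad S=H^mG^n.
\]
Size is multiplicative and $\fm$ is prime, so $g$ is irreducible in $\Z[x]$.

By the pigeonhole principle, $\fm\cap V_j$ has a non-zero element of height at most $p^{1/(j+1)}$. Taking $j=\lfloor\sqrt\delta\,n\rfloor$ gives
\begin{equation}\label{eq:size}
S\ll H^{2\sqrt\delta\,n},\qquad\text{and so}\qquad m\le2n,\quad G\ll H^2.
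\end{equation}
In particular $\|g\|<p$, so $g$ is not constant. It is therefore primitive. Minimality says that
\begin{equation}\label{eq:minimal}
\Ma(u)\ge GH^{(m-\deg u)/n}\qquad\text{for all non-zero }u\in\fm.
\end{equation}
Since $\Ma(g')\ll G$, this shows that $g'\notin\fm$, and hence $g\notin\fm^2$.

If $(f,\fm)$ is a pair as in the proposition, then $g\nmid f$. Otherwise $f$ would equal $g$ times an integer prime to $p$, and would not lie in $\fm^2$.

We now fix $g$, and consider only the pairs $(f,\fm)$ with $g_\fm=g$. We first count the residues of $f$ modulo $g$, and then their lifts.

\subsection{Counting residues}

\begin{lemma}\label{lem:residues}
The number of values taken by $(f\bmod g,\fm)$ is
\[
O\left(\frac{H^\eps\,T(g)\,S}{YG^{m-1}}\right).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: normalisation.} The proof uses only the following facts. The polynomial $g$ is primitive and irreducible, with $\|g\|\asymp G\ll H^2$. We have $g\in\fm\setminus\fm^2$, and if $m\ge2$ then the non-zero elements of $\fm\cap V_{m-2}$ have height $\gg G$. Finally $f\in\fm^2\cap V_n$, with $\|f\|\ll H$ and $g\nmid f$.

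Choose $b\in\{0,\dots,m\}$ with $|g(b)|\gg G$. As $0<|g(b)|<p$, we have $\fm\ne(p,x-b)$. So the change of variables $u\mapsto x^ju(b+1/x)$ on each $V_j$ takes $\fm$ to another point above $p$. It preserves the facts above, and the ring $R_g$. We may therefore assume that the leading coefficient $g_m$ of $g$ satisfies $|g_m|\asymp G$.

Write $K$, $\xi$, $R=R_g$ and $I$ as in Section \ref{subs:rings}. For $z\in K\otimes\R$, let $|z|$ be the operator norm of multiplication by $z$ in the basis $1,\xi,\dots,\xi^{m-1}$. This norm is submultiplicative. Since $g/g_m$ has bounded coefficients, $|z|$ is comparable to the largest coordinate of $z$, uniformly in $g$. We measure volumes in the same coordinates.

The residue of $f$ is the non-zero element $z=f(\xi)\in I^n$, and $|z|\ll H$. As $p\nmid g_m$, the point $\fm$ corresponds to a prime $\fp$ of $R$ of index $p$. This prime is invertible because $g\notin\fm^2$. Hence
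\[
zI^{-n}=\fp^2\fb
\]
for an invertible ideal $\fb\subset R$, with $\Nm\fb\asymp|\Nm z|\,G^n/Y^2\ll S/Y^2$. We have to count the pairs $(z,\fp)$. Losing a factor $O(\log H)$, we restrict to a dyadic range $B\le\Nm\fb<2B$.

\emph{Step 2: division into classes.} Let $U=\{\exp a:a\in K\otimes\R,\ |a|\le1\}$. This set is bounded, and it contains the ball of radius $1/2$ about $1$. Each set $zU$ thus has volume $\gg BY^2/G^n$ and lies in a ball of radius $O(H)$ about $0$. A maximal disjoint collection of these sets has $O(S/(BY^2))$ members $z_iU$. Every $z$ that occurs is of the form $z_i\exp a$ with $|a|\le2$, for some $i$.

Sort the pairs $(z,\fp)$ according to this index $i$, the ideal $\fb$, and the class of $\fp$ in $\Pic(R)$. The ideal $\fb$ determines the class of $\fp^2$. By Lemma \ref{lem:ideals}, the number of classes of pairs is therefore
\begin{equation}\label{eq:classes}
\ll\frac{S}{BY^2}\cdot BH^\eps\cdot T(g)=\frac{H^\eps T(g)S}{Y^2}.
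\end{equation}

Consider one class, and fix a member $(z_*,\fp_*)$. For any other member we can write
\[
\fp=w\fp_*,\qquad z/z_*=\eta w^2=\exp(2a),
\]
where $w\in K^\times$, $|a|\le2$, and $\eta$ lies in a fixed set of at most $2^m$ representatives of $R^\times/R^{\times2}$. Then $w\exp(-a)$ is a square root of $\eta^{-1}$ in $K\otimes\R$, so it takes at most $4^m$ values. Subdivide the class according to this value, and fix a member $(z_0,\fp_0)$ of a subclass, with associated elements $w_0$ and $a_0$. For any member of the subclass, $v=w/w_0$ equals $\exp(a-a_0)$, so that
\begin{equation}\label{eq:v}
z=v^2z_0,\qquad\fp=v\fp_0,\qquad v\in\fp_0^{-1},\qquad|v|\le e^4.
\end{equation}
In view of \eqref{eq:classes}, it remains to show that there are $O(Y/G^{m-1})$ such $v$.

\emph{Step 3: duality.} Let $\fm_0$ be the point corresponding to $\fp_0$, and let $p_0$ be the prime below it. If $m=1$ then $\fp_0^{-1}=p_0^{-1}\Z$, and the claim is clear. Let $m\ge2$. Attach to $v$ the linear form
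\[
\lambda_v(u)=\Tr\frac{v\,u(\xi)}{g'(\xi)}\qquad(u\in V_{m-2}).
\]
By \eqref{eq:euler}, $g_m\lambda_v(u)$ is the last coordinate of $vu(\xi)$. Hence $|\lambda_v(u)|\ll\|u\|/G$. If $u$ lies in $\Gamma=\fm_0\cap V_{m-2}$, then $u(\xi)\in\fp_0I^{m-2}$, and so $\lambda_v(u)\in\Z$ by \eqref{eq:dual} and \eqref{eq:v}.

The lattice $\Gamma$ has rank $m-1$ and covolume $p_0$. The elements $\gamma_1,\dots,\gamma_{m-1}$ of a reduced basis all have height $\gg G$, by the minimality of $g$. The number of possible forms $\lambda_v$ is therefore
\[
\ll\prod_{i=1}^{m-1}\left(1+\frac{\|\gamma_i\|}{G}\right)\ll\frac{p_0}{G^{m-1}}.
\]
The kernel of $v\mapsto\lambda_v$ on $K$ is one-dimensional, and equals $\Q$ by \eqref{eq:euler}. Also $\Q\cap\fp_0^{-1}=\Z$, because an ideal of prime index cannot lie in $\ell R$ for a prime $\ell$ when $m\ge2$. So each form $\lambda_v$ comes from $O(1)$ elements $v$ satisfying \eqref{eq:v}.
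\end{proof}

\subsection{Counting lifts}

\begin{lemma}\label{lem:lifts}
Suppose that a value of $(f\bmod g,\fm)$ comes from more than one $f$. Then $G\ll H$, and the value comes from $O(H^{n+1}/(SG))$ polynomials $f$.
\end{lemma}
\begin{proof}
Two such polynomials differ by $ag$, where $a\in V_{n-m}$ and $\|a\|\ll H/G$. By \eqref{eq:primary} we have $a\in\fm$. If $a\ne0$, comparing its size with that of $g$ gives
\[
S\ll H^{n-m}(H/G)^n=H^{2n}/S.
\]
Thus $S\ll H^n$, which means that $H^{m/n}\ll H/G$. In particular $G\ll H$.

Define $j\geq0$ by $H^j\le G^n<H^{j+1}$. Then $H^j\ll H^{n-m}$, so $j\le n-m$. By \eqref{eq:minimal}, the non-zero elements of $\fm\cap V_j$ have height $\gg H^{m/n}$. Once the coefficients of $a$ in degrees above $j$ are fixed, the possible $a$ are therefore separated by $\gg H^{m/n}$. The number of $a$ is
\[
\ll\left(\frac HG\right)^{n-m+1}H^{-m(j+1)/n}\le\left(\frac HG\right)^{n-m+1}G^{-m}=\frac{H^{n+1}}{SG}.\qedhere
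\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Fix $m\le2n$ and a dyadic range for $G$. By Proposition \ref{prop:torsion}, the sum of $T(g)/G^{m-1}$ over the corresponding $g$ is $O(G^{3+\eps})$. Lemmas \ref{lem:residues} and \ref{lem:lifts}, together with \eqref{eq:size}, bound the number of pairs with such a $g$ by
\[
O\left(\frac{H^\eps}{Y}\left(G^3H^{2\sqrt\delta\,n}+G^2H^{n+1}\right)\right).
\]
Here $G\ll H^2$ always, and the second term occurs only when $G\ll H$. Summing over $m$ and the $O(\log H)$ ranges for $G$ completes the proof.
\end{proof}

\subsection{Fields of small discriminant}

\begin{proof}[Proof of Proposition \ref{prop:smalldisc}]
Losing a factor $H$, we assume that $f$ is primitive. Let $\theta\in K$ be a root of $f$, and put $L=H^{1/150}$ and $a=\lfloor n/12\rfloor$.

A non-zero element of the inverse different of $K$ has norm at least $1/|D_K|$, and hence length $\gg1/L$ in the Minkowski embedding. By duality, $\oO_K$ has a basis all of whose conjugates are $O(L)$; this bound appears in \cite{BSTTTZ}.

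Consider the condition on $\eta\in K$ that
\begin{equation}\label{eq:indep}
\theta^i\eta^j\quad(0\le i<a,\ 0\le j<12)\quad\text{are linearly independent over }\Q.
\end{equation}
It holds for $\eta=\theta^a$. So it is implied by the non-vanishing of a certain minor, which is a non-zero polynomial of bounded degree in the coordinates of $\eta$. We can therefore choose $\eta\in\oO_K$ satisfying \eqref{eq:indep} with bounded coordinates in our basis. Its conjugates are $O(L)$.

We now look for relations between $\theta$ and $\eta$. A fractional ideal $\fa$ has $O(1+\prod_\sigma C_\sigma/\Nm\fa)$ elements $z$ with $|\sigma z|\le C_\sigma$ for all embeddings $\sigma$. Indeed, the region can be cut into that many cells within which differences have norm less than $\Nm\fa$.

Let $(A,B)$ be $(2a,12)$ or $(a,24)$. There are at least $Q^{24a}$ polynomials $P\in\Z[x,y]$ with $\deg_xP<A$, $\deg_yP<B$ and coefficients in $[0,Q]$. The values $P(\theta,\eta)$ lie in $(\oO_K+\oO_K\theta)^A$, which has norm $|a_n|^{-A}$. Their conjugates are $O(QL^B\max(1,|\sigma\theta|)^A)$. The number of values is therefore
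\[
O(Q^nL^{nB}\Ma(f)^A)=O(Q^nH^{A+nB/150}).
\]
Hence there is a non-zero relation $P(\theta,\eta)=0$ of this shape with coefficients at most $Q$ in absolute value, where $Q^{24a-n}\asymp H^{A+nB/150}$.

Let $P_1$ and $P_2$ be the relations of the two shapes, and put $\kappa=24a/(24a-n)\le2.02$. The number of possible pairs $(P_1,P_2)$ is
\[
\ll H^{\kappa(3a+36n/150)}\le H^{0.49\kappa n}\le H^{0.99n}.
\]
The greatest common divisor of $P_1$ and $P_2$ has degree less than $a$ in $x$ and less than $12$ in $y$. By \eqref{eq:indep} it does not vanish at $(\theta,\eta)$. So $(\theta,\eta)$ is a common zero of the two coprime cofactors. By B\'ezout's theorem, each pair $(P_1,P_2)$ allows $O(1)$ values of $\theta$, and $\theta$ determines $f$ up to sign.
\end{proof}

\section{Primes of intermediate size}\label{sec:medium}

In this section $\cF$ is an admissible family, with notation as in Section \ref{subs:families}.

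\begin{prop}\label{prop:medium}
The number of irreducible $f\in\cF(H)$ which lie in $\fm^2$ for some point $\fm$ above a prime $p\in(H^{2/3},H^{n/50}]$ is $O(H^{d-1/50})$.
\end{prop}

As in the Ekedahl sieve, we will use repeatedly that a non-zero integer of size $H^{O(1)}$ has $O(1)$ prime factors in this range.

We use a slightly different auxiliary polynomial. Put $l=\lfloor n/10\rfloor$. For each $\fm$, choose a non-zero $g\in\fm\cap V_l$ whose Mahler measure $G$ is least. Passing to a factor, we may take $g$ irreducible in $\Z[x]$. The pigeonhole principle gives
\[
G\ll p^{1/(l+1)}\le H^{1/5},
\]
so $g$ is non-constant and primitive. It is coprime to every irreducible $f\in V_n$. Fix a constant $C_0\ge2$, depending only on $n$, such that $\|g'\|\le C_0G$. We divide the points into three types.
\begin{enumerate}
\item[(I)] $G\le H^{1/(4n)}$.
\item[(II)] $G>H^{1/(4n)}$, and some $h\in\fm\cap V_{2l}$ with $\|h\|\le C_0G$ is not divisible by $g$.
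\item[(III)] $G>H^{1/(4n)}$, and there is no such $h$.
\end{enumerate}
The proposition follows from the next three lemmas.

\begin{lemma}
Points of type (I) account for $O(H^{d-1/2})$ polynomials $f$.
\end{lemma}
\begin{proof}
There are $O(H^{(l+1)/(4n)})=O(H^{1/30})$ choices of $g$. Fix one, with root $\xi$. If $\xi\in\Sigma$, then $g$ is one of finitely many linear polynomials. Its resultant with $f$ is then a non-zero multiple of $p^2$ of size $O(H)$, which is impossible.

So $W_{ij}(\xi)\ne0$ for some $i,j$. The resultant of $g$ and $W_{ij}$ is non-zero and $O(G^{2n})=O(H^{1/2})$, so it is prime to $p$. Hence $W_{ij}\notin\fm$.

The polynomial $w=u_if'-u_i'f$ lies in $\fm$. It does not depend on $t_i$, and the coefficient of $t_j$ in it is $W_{ij}$. Thus $w(\xi)=0$ for only $O(H^{d-1})$ members of $\cF(H)$.

For the other members, fix all coordinates except $t_i$. Then $p$ divides the non-zero resultant of $g$ and $w$, and $g\in\fm$, so there are $O(1)$ choices of $\fm$. One of $u_i,u_i'$ lies outside $\fm$, while $f$ and $f'$ lie in $\fm$. This determines $t_i$ modulo $p$, leaving $O(H^{1/3})$ values. Each $g$ therefore accounts for $O(H^{d-2/3})$ polynomials.
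\end{proof}

\begin{lemma}
There are $O(H^{d-2/5})$ pairs $(f,\fm)$ with $\fm$ of type (II).
\end{lemma}
\begin{proof}
Write $\fm=(p,x-r)$, and let $\fn=(p,(x-r)^2)\supset\fm^2$. The polynomials $g^2$ and $h^2$ lie in $\fn$, are coprime over $\Q$, and have total degree at most $6l$. Their multiples by powers of $x$ that lie in $V_{6l}$ therefore span $V_{6l}\otimes\Q$. So the lattice $\fn\cap V_{6l}$ has a basis of height $O(G^2)$. As this lattice contains $p\notin\fm^2$, some basis element $u$ lies outside $\fm^2$.

Choose a constant $c_0>0$ so that every $a\in V_l$ with $\|a\|\le c_0G$ has $\Ma(a)<G$. There are $\gg G^{l+1}$ elements $a\in V_l$ with coefficients in $[0,c_0G]$. By (F2), the products $au$ lie in $O(G^{3k})$ classes modulo $\Lambda$. Since $l>3k$ and $G$ is large, subtracting two of them gives a non-zero $a$ with $\|a\|\le c_0G$ and $au\in\Lambda$. The minimality of $g$ shows that $a\notin\fm$. By \eqref{eq:primary}, the polynomial $w_\fm=au$ satisfies
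\[
w_\fm\in(\Lambda\cap\fn)\setminus\fm^2,\qquad 0<\|w_\fm\|\ll G^3\ll H^{3/5}.
\]
In particular $w_\fm$ is non-zero modulo $p$.

For each pair $(f,\fm)$ and each integer $1\le s\le H^{2/5}$, form $F=f+sw_\fm$. This is a member of $\cF\cap\fn$ of height $O(H)$. We discard the $O(1)$ values of $s$ for which $\Delta(F)=0$ or $F\equiv0\pmod p$.

Now $F$ determines $\fm$ up to $O(1)$ choices, because $p\mid\Delta(F)$ and $r$ is a root of $F$ modulo $p$. By \eqref{eq:primary}, $F$ and $\fm$ determine $s$ modulo $p$, and hence determine $s$ and $f$. There are $O(H^d)$ polynomials $F$, so there are $O(H^{d-2/5})$ pairs.
\end{proof}

\begin{lemma}
There are $O(H^{d-1/50})$ pairs $(f,\fm)$ with $\fm$ of type (III).
\end{lemma}
\begin{proof}
For a point of this type $g'\notin\fm$, so $g\notin\fm^2$. Also $\fm\cap V_{2l}$ has only $O(1)$ elements of height at most $2G$, since each is $g$ times a polynomial of bounded Mahler measure.

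Fix $g$, and let
\[
\mathcal A=\{a\in V_{2l}:\|a\|\le G,\ ag\in\Lambda\}.
\]
By (F2) and the pigeonhole principle, $\#\mathcal A\gg G^{2l+1-2k}$. For each pair $(f,\fm)$ belonging to $g$ and each $a\in\mathcal A$, form $F=f+ag$. This is a member of $\cF\cap\fm$ of height $O(H)$, and it is coprime to $g$.

The polynomial $F$ determines $\fm$ up to $O(1)$ choices, because $p$ divides its resultant with $g$. Given $F$ and $\fm$, any two possible values of $a$ differ by an element of $\fm$, by \eqref{eq:primary}. So there are $O(1)$ such values. The number of pairs belonging to $g$ is therefore $O(H^dG^{-(2l+1-2k)})$.

A dyadic range for $G$ contains $O(G^{l+1})$ polynomials $g$, and so contributes $O(H^dG^{-(l-2k)})$. The lemma follows on summing over $G>H^{1/(4n)}$, as $(l-2k)/(4n)>1/50$.
\end{proof}

\section{Proof of the main results}\label{sec:final}

\subsection{Tail estimates}

\begin{proof}[Proof of Theorem \ref{theo:tail}]
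The bound is trivial for $Y<H^3$, so assume $Y\ge H^3$. Cover the primes $Y<p\le H^{299n/300}$ by dyadic ranges $(Y',2Y']$, where $Y'=H^{\delta n}$ and $\delta\le299/300$. For such $\delta$,
\[
2\sqrt\delta-\delta=1-(1-\sqrt\delta)^2\le1-\frac1{360000}.
\]
By Proposition \ref{prop:large}, these primes contribute $O(H^{n+4}/Y+H^{n+8-n/360000})$. The last exponent is at most $(1-c)n$, because $n\ge10^7$.

Now let $p>H^{299n/300}$. The primitive part of $f$ is also singular above $p$, so its ring has index divisible by $p$ in $\oO_K$. Hence $|D_K|\ll H^{2n-2}/p^2\le H^{n/150-2}$. By Proposition \ref{prop:smalldisc}, there are $O(H^{0.99n+1})$ such $f$.
\end{proof}

For the rest of this section, fix an admissible $\cF$ and one of the two counting problems. Call $f$ \emph{bad at $p$} if $p^2\mid\Delta(f)$, or if $f$ is not regular at $p$, respectively. In both problems this depends only on $t\bmod p^2$, and implies $p\mid\Delta(f)$.

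In the first problem we may assume that $\Delta(f_t)$ is squarefree in $\Q[t]$. Indeed, suppose that $D^2\mid\Delta(f_t)$ for a non-constant $D\in\Z[t]$. A squarefree value requires $D(t)=\pm1$, so the count is $O(H^{d-1})$. By the theorems of Lang--Weil and Chebotarev, $D$ has $\gg p^{d-1}$ zeros modulo $p$ for a set of primes of positive density. So $\prod\alpha_p=0$, and the formula holds.

\begin{prop}\label{prop:familytail}
For $Y\ge1$, the number of $f\in\cF(H)$ that are bad at some prime $p>Y$ is $O(H^d/Y+H^{d-1/50})$.
\end{prop}
\begin{proof}
We may take $Y$ large. Let $Z$ be as in Lemma \ref{lem:codim}. Since $Z_\C$ has codimension at least $2$, the quantitative Ekedahl sieve (\cite{Ekedahl}, \cite[Theorem 3.3]{BhaSieve}) applies. It states that only $O(H^d/Y+H^{d-1})$ integer vectors $t=O(H)$ reduce into $Z(\F_p)$ for some $p>Y$.

By (F3), it remains to count the irreducible $f$ that are singular at an element of $\PP^1(\F_p)$ for some $p>Y$. The primes $p\le H^{2/3}$ contribute $O(H^d/Y+H^{d-1/3})$, by Lemma \ref{lem:small}. For larger $p$ the singularity is not at infinity, since $0<|a_n|<p^2$. The primes in $(H^{2/3},H^{n/50}]$ contribute $O(H^{d-1/50})$, by Proposition \ref{prop:medium}.

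For $p>H^{n/50}$ we ignore the condition $f\in\cF$ and apply Theorem \ref{theo:tail}. The contribution is
\[
O(H^{n+4-n/50}+H^{(1-c)n})=O(H^{d-1}),
\]
because $d-1=n-k\ge(1-c)n$.
\end{proof}

\subsection{A squarefree sieve}

\begin{proof}[Proof of Theorem \ref{theo:linear}]
Let $\omega(p)$ be the $p$-adic density of the members of $\cF$ that are bad at $p$, and extend $\omega$ multiplicatively to squarefree integers. Lemmas \ref{lem:small} and \ref{lem:codim} give $\omega(p)\ll p^{-2}$, so $\omega(e)\ll e^{-2+\eps}$.

Put $Y=H^{1/10}$. For squarefree $e\le Y^2$, (F1) shows that the number of $f\in\cF(H)$ that are bad at every prime dividing $e$ is
\[
N_e=\omega(e)\#\cF(H)+O(H^{d-1+\eps}).
\]

Let $q(f)$ be the product of the primes $p\le Y$ at which $f$ is bad. If $q(f)\le Y$, then the sum $\sum_{e\mid q(f),\,e\le Y}\mu(e)$ equals $1$ when $q(f)=1$, and $0$ otherwise. If $q(f)>Y$, then $q(f)$ has a divisor in $(Y,Y^2]$. In that case the sum is $O(H^\eps)$ when $\Delta(f)\ne0$, and it is $O(Y)$ for the $O(H^{d-1})$ members with $\Delta(f)=0$. With $e$ running over squarefree integers, we get
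\begin{align*}
\#\{f\in\cF(H):q(f)=1\}&=\sum_{e\le Y}\mu(e)N_e+O\Bigl(H^\eps\sum_{Y<e\le Y^2}N_e+YH^{d-1}\Bigr)\\
&=\#\cF(H)\prod_p(1-\omega(p))+O(H^{d-1/10+\eps}).
\end{align*}
By Proposition \ref{prop:familytail}, removing the $f$ that are bad at a prime $p>Y$ changes this by $O(H^{d-1/50})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Here $\Lambda$ is spanned by the monomials $x^j$ with $j\notin J$. It contains two consecutive monomials $u=x^j$ and $v=x^{j+1}$, for which $uv'-u'v=x^{2j}$. This gives (A2), and shows that $\cF$ has no common zero in $\C^\times$. The hypothesis on $a_0$ and $a_n$ excludes a common zero at $0$ or $\infty$. So $\cF$ is admissible, and Theorem \ref{theo:linear} applies. The positivity statement is Proposition \ref{prop:positive} below.
\end{proof}

\appendix
\section{Local densities}\label{app:local}

\begin{prop}\label{prop:positive}
Under conditions 1 and 2 of Theorem \ref{theo:main}, we have $\prod_p\beta_p\ge\prod_p\alpha_p>0$.
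\end{prop}
\begin{proof}
Lemma \ref{lem:weak} gives $\beta_p\ge\alpha_p$. It suffices to show that $\alpha_p>0$ for all $p$, and that $1-\alpha_p=O(p^{-2})$. Choose the free coefficients of $f$ uniformly at random in $\Z_p$.

Let $q\ne x$ be a monic irreducible polynomial over $\F_p$ of degree $e\le n/2$. Any $2e$ consecutive monomials form a basis of $\F_p[x]/(q^2)$. The set $\{0,\dots,n\}$ contains at least $n/(4e)$ disjoint blocks of $2e$ consecutive integers, so one block contains at most $4ce\le e/100$ elements of $J$. Hence $q^2$ divides $f\bmod p$ with probability at most $p^{-2e+\lfloor e/100\rfloor}$.

There are at most $p^e/e$ polynomials $q$ of degree $e$. So $f\bmod p$ is divisible by $q^2$ for some $q$ with $2\le\deg q\le n/2$ with probability at most
\[
\sum_{e\ge2}\frac{p^{-e+\lfloor e/100\rfloor}}{e}\le\frac4{p^2}\sum_{e\ge2}\frac{2^{-e+\lfloor e/100\rfloor}}{e}<\frac{0.8}{p^2}.
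\]
Each element of $\F_p^\times$ is a multiple root with probability at most $p^{-2}$; these events include the case $f\equiv0$. By conditions 1 and 2, the same bound holds at $0$ and $\infty$. Thus $p\mid\Delta(f)$ with probability less than $(p+1.8)/p^2\le0.95$, and so $\alpha_p>0$.

Now let $p$ be large. We have just seen that a multiple root outside $\F_p^\times$ occurs with probability $O(p^{-2})$. Some four consecutive coefficients are free, so a triple root in $\F_p^\times$, or two double roots there, also occur with probability $O(p^{-2})$. In the remaining cases, Lemma \ref{lem:weak} shows that $p^2\mid\Delta(f)$ only if $f$ is singular at an element of $\PP^1(\F_p)$. By Lemma \ref{lem:small}, this has probability $O(p^{-2})$.
\end{proof}

\end{document}
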